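\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{conj}[theo]{{\sc Conjecture}}
\newtheorem{remark}[theo]{{\sc Remark}}
\numberwithin{equation}{section}

\title[One-dimensional Schr\"odinger map flow]{On the one-dimensional Schr\"odinger map flow for almost Hermitian targets and for maps of finite energy}
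\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Schr\"odinger map flow from the line or the circle into any compact almost Hermitian manifold is globally well-posed in $H^k$ for all integers $k\ge2$. For K\"ahler targets we prove the same in the energy space $H^1$, and we construct an almost Hermitian target for which this is false.
\end{abstract}

\maketitle

\section{Introduction}

This article contains three results on the Cauchy problem for the Schr\"odinger map flow on the line and on the circle. First, the flow exists for all time for every compact almost Hermitian target, and in particular for every compact symplectic one. Second, for K\"ahler targets it is globally well-posed for all initial maps of finite energy. Third, these two statements cannot be merged: without the K\"ahler condition the flow may be discontinuous in the energy space.

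Let $M$ be $\R$ or $S^1=\R/2\pi\Z$. Let $(N,J,h)$ be a compact connected almost Hermitian manifold of dimension $2n$, with Levi-Civita connection $\nabla$. The Schr\"odinger map flow is
\begin{equation}\label{flow}
u_t=J\nabla_xu_x,\qquad u(0)=u_0 .
\end{equation}
It conserves the energy $E(u)=\frac12\int_M|u_x|^2dx$. When the two-form $h(J\cdot,\cdot)$ is closed, (\ref{flow}) is the Hamiltonian flow of $E$ introduced in \cite{DW1,TU}. Replacing $J$ by $-J$ reverses time, so the sign convention is immaterial and it suffices to prove estimates for $t\ge0$.

Fix an isometric embedding $N\subset\R^d$. Let $\cJ(p)$ be the orthogonal projection onto $T_pN$ followed by $J_p$. This is a skew-symmetric matrix, and (\ref{flow}) reads $u_t=\cJ(u)u_{xx}$. By a solution we mean a continuous map, of locally bounded energy in time, that satisfies this equation in the sense of distributions. We denote by $H^k(M,N)$ the space of maps with $u_x\in H^{k-1}$, with the distance $\|u-v\|_{H^k}$ (which may be infinite if $M=\R$).

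For K\"ahler targets local existence is due to Ding--Wang \cite{DW2} and McGahagan \cite{M}. When $\nabla J\ne0$ the energy method loses a derivative. Chihara overcame this on closed domains, and we use the following case of his theorem.

\begin{theo}\label{chihara}{\rm(See \cite{Ch}.)}
Let $M$ be a circle of any length and let $k\ge3$. For $u_0\in H^{2k}(M,N)$, equation (\ref{flow}) has a unique solution in $C([-T,T],H^{2k}(M,N))$, where $T>0$ depends on $u_0$ only through $\|u_0\|_{H^6}$.
\end{theo}

The global theory has been guided by the following conjecture.

\begin{conj}{\rm(See \cite{D}.)}
If the domain is one-dimensional and the target is compact and K\"ahler, then (\ref{flow}) is globally well-posed.
\end{conj}

The target $S^2$ goes back to \cite{SSB}, and locally symmetric targets were treated by Koiso \cite{Ko}. Chang, Shatah and Uhlenbeck \cite{CSU} handled maps from $\R$ into Riemann surfaces. Rodnianski, Rubinstein and Staffilani \cite{RRS} proved global well-posedness in $H^k$, $k\ge2$, for maps from $\R$ into K\"ahler manifolds and from $S^1$ into Riemann surfaces. Wang and Zhou \cite{WZ} then settled the conjecture, again for $k\ge2$, by means of a div-curl lemma.

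Less is known below $H^2$. Rough maps from $\R$ to $S^2$ were recovered from solutions of the cubic nonlinear Schr\"odinger equation in \cite{NSVZ}. For maps from $S^1$ to $S^2$, Jerrard and Smets \cite{JS} proved a weak-strong stability estimate modulo translations. They point out that uniqueness and conservation of energy were open in $H^1$ even for this target. Low regularity local results on tori of dimension at least two are in \cite{TZ}. We know of no earlier global well-posedness theorem for general non-K\"ahler targets, nor of one in $H^1$ for general K\"ahler targets.

Our results are the following.

\begin{theo}\label{main1}
Let $M=\R$ or $S^1$, let $N$ be a compact almost Hermitian manifold, and let $k\ge2$ be an integer. For each $u_0\in H^k(M,N)$, equation (\ref{flow}) has a solution $u\in C(\R,H^k(M,N))$. It is unique among solutions with $u_x\in L^\infty_{loc}(\R,H^1)$, and it depends continuously on $u_0$, locally uniformly in time. Moreover
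\[
\|u_x(t)\|_{H^1}\le Ce^{C|t|}(1+\|u_x(0)\|_{H^1}),
\]
where $C$ depends only on $N$ and $E(u_0)$.
\end{theo}

\begin{theo}\label{main2}
Let $M=\R$ or $S^1$ and let $N$ be a compact K\"ahler manifold. For each $u_0\in H^1(M,N)$, equation (\ref{flow}) has a solution $u\in C(\R,H^1(M,N))$ with $u_x\in L^4_{loc}(\R,L^4)$. It is unique among solutions with $u_x\in L^\infty_{loc}(\R,L^2)\cap L^2_{loc}(\R,L^4)$. It conserves the energy and depends continuously on $u_0$, locally uniformly in time. Any two such solutions satisfy
\[
\|u(t)-v(t)\|_{L^2}\le Ce^{C|t|}\|u_0-v_0\|_{L^2},
\]
where $C$ depends only on $N$ and on the two energies.
\end{theo}

\begin{theo}\label{main3}
There is an almost complex structure on a flat ten-dimensional torus $N$, compatible with the metric, with the following property. There are smooth maps $u_0^\ep,v_0^\ep:S^1\to N$ that converge as $\ep\to0$ to one and the same map, in $H^s$ for every $s<21/20$, but whose solutions satisfy
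\[
\|u^\ep(t)-v^\ep(t)\|_{L^2}\ge c\,t^{5/2},\qquad 0\le t\le t_0,
\]
with $c,t_0>0$ independent of $\ep$.
\end{theo}

\begin{remark}{\rm
By Theorem \ref{main3}, on the circle the range of integers $k$ in Theorem \ref{main1} is optimal, and Theorem \ref{main2} does not extend to all almost Hermitian targets. We treat only compact targets, as in the conjecture, whereas \cite{RRS,WZ} allow complete targets of bounded geometry. We do not decide whether Theorem \ref{main2} holds for all symplectic targets, or for all almost Hermitian targets when $M=\R$.}
\end{remark}

Here are the main ideas. As in \cite{CSU,RRS} we work with the equation for $\psi=u_x$.

For Theorem \ref{main1} we use the canonical Hermitian connection. The only quadratic term is then of the type $\bar\psi\bar\psi_x$, which is nonresonant (compare \cite{G}); the same algebraic fact underlies \cite{Ch}. We remove this term by a normal form \cite{Sh}, built here from the covariant heat semigroup, and we use the associated modified energy (compare \cite{HITW}). A quartic expression remains, which must be estimated with no loss. We do this on time intervals of length comparable to $1/\|\psi\|_{H^1}$, in the spirit of \cite{BGT,IKT}. Bilinear estimates and oscillation in time control every interaction except that of four equal frequencies, and there the quartic expression vanishes.

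For Theorem \ref{main2} the obstacle is the one described in \cite[\S4]{RRS}. The holonomy produces a first-order term with a time-dependent matrix coefficient, which cannot in general be diagonalized with bounds. We show that the $L^4$ estimate of Zygmund and Bourgain \cite{Z,Bo} holds for every bounded Hermitian coefficient, so that no diagonalization is needed.

For Theorem \ref{main3} we arrange that the holonomy dephases two high frequency waves, and that this dephasing in turn drives the holonomy. The result is a differential equation with a non-Lipschitz right-hand side.

Section \ref{s2} derives the equations. Sections \ref{s3} and \ref{s4} give the estimates for smooth solutions, and Section \ref{s5} deduces Theorems \ref{main1} and \ref{main2}. Section \ref{s6} contains the example.

\section{The flow in a unitary frame}\label{s2}

We call a map \emph{regular} if $u_x\in H^m$ for all $m$, and a solution regular if $u_x$ is continuous in time with values in every $H^m$. Unless stated otherwise, constants depend only on $N$ and on an upper bound for the energy. We write $\|\cdot\|_p$ for the norm of $L^p(M)$ and $\la\cdot,\cdot\ra$ for the real $L^2$ inner product. The letter $S$ denotes a smooth tensor on $N$, evaluated along $u$, which may change from line to line.

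Put $K_X=\frac12J\nabla_XJ$. This endomorphism is skew and anticommutes with $J$, and the connection $D_X=\nabla_X-K_X$ preserves both $h$ and $J$. We regard $u^*TN$ as a Hermitian bundle with $i=J$. We write $D=D_x$ and define Sobolev norms of sections using $D$. Let $R$ be the curvature of this connection.

Let $u$ be a regular solution and $\psi=u_x$. Then
\begin{equation}\label{ut}
u_t=iD\psi+iK_\psi\psi,\qquad F:=[D_t,D]=R(iD\psi,\psi)+S(\psi,\psi,\psi).
\end{equation}
We have $\nabla_t\psi=\nabla_xJ\nabla_x\psi$. Since $K$ anticommutes with $J$,
\[
\nabla_xJ\nabla_x=JD^2+JK_{D\psi}+J(D_\psi K)_\psi-JK_\psi^2 .
\]
Hence
\begin{equation}\label{eq}
\cL\psi:=D_t\psi-iD^2\psi=\cN(D\psi,\psi)+\cC(\psi),
\end{equation}
where
\[
\cN(X,Y)=(JK_X-K_{JX})Y,\qquad
\cC(\psi)=\big(J(D_\psi K)_\psi-JK_\psi^2-K_{JK_\psi\psi}\big)\psi .
\]
The following properties are immediate from these formulas:
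\begin{equation}\label{alg}
\begin{gathered}
\cN(iX,Y)=\cN(X,iY)=-i\cN(X,Y),\\
\cN(X,\cdot)\ \text{is skew},\qquad h(\cC(X),X)=0 .
\end{gathered}
\end{equation}

Let $\tau_yf(x)$ be the parallel transport of $f(x+y)$ back to $x$. Functions of $D$, such as $e^{sD^2}$, are averages of the operators $\tau_y$ with the usual kernels on $\R$. Since $[D_t,\tau_y]=\int_0^y\tau_zF\tau_{y-z}\,dz$,
\begin{equation}\label{comm}
|[D_t,\tau_y]f|(x)\le|f(x+y)|\,\Big|\int_x^{x+y}|F|\Big|\le(1+|y|)\|F\|_1|f(x+y)| .
\end{equation}

We use the following version of the frames of \cite{CSU,RRS}.

\begin{lem}\label{gauge}
There is $\ep_0=\ep_0(n)>0$ with the following property. Let $(D_t,D)$ be a smooth unitary connection on a Hermitian bundle of rank $n$ over $I\times M$, with curvature $F$ satisfying $\|F\|_{L^1(I\times M)}\le\ep_0$. Then there is a unitary frame in which
\[
D=\pa_x+i\Theta(t),\quad D_t=\pa_t+A,\qquad |\Theta|\le1,\quad\|A(t)\|_\infty\lesssim\|F(t)\|_1 .
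\]
Here $\Theta$ is Hermitian and independent of $x$, and $\Theta=0$ if $M=\R$.
\end{lem}

\begin{proof}
On $I\times\R$ take a frame that is parallel in $t$ along $x=0$ and parallel in $x$ everywhere. In it $D=\pa_x$ and $D_t=\pa_t+A^0$, with $A^0=-\int_0^xF$. This settles the case of the line.

On the circle, sections are functions with $f(x+2\pi)=U(t)f(x)$, where $U$ is unitary and $U'=-A^0(t,2\pi)U$. So $|U(t)-U(t_0)|\le\ep_0$. The spectrum of $U(t_0)$ omits an arc of length $2\pi/n$. For small $\ep_0$, a single branch of the logarithm is therefore holomorphic on a fixed neighborhood of the spectra of all the $U(t)$. Put $\Theta=(2\pi i)^{-1}\log U$. Then $|\Theta'|\lesssim|U'|\le\|F(t)\|_1$, and the substitution $f=e^{ix\Theta}\tilde f$ gives the required periodic frame.
\end{proof}

We also need a standard fact about dependence on a parameter.

\begin{lem}\label{param}
Regular solutions are determined by their initial data. Let $u^\sigma$, $0\le\sigma\le1$, be regular solutions on $[0,T]$ with $u_x^\sigma$ uniformly bounded in every $H^m$. Assume that $u^\sigma(0)-u^0(0)$ is smooth in $\sigma$ with values in every $H^m$. Then $u^\sigma-u^0$ is Lipschitz in $\sigma$ with values in $C([0,T],H^1)$, and differentiable with values in every $C([0,T],H^m)$.
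\end{lem}

\begin{proof}
Let $z_t=\cJ(u)z_{xx}+az+f$, with $a$ and $a_x$ bounded. The skew-symmetry of $\cJ$ gives $\frac d{dt}\|z\|_{H^1}\lesssim\|z\|_{H^1}+\|f\|_{H^1}$. The difference of two solutions satisfies such an equation with $f=0$. This gives uniqueness and the Lipschitz bound.

By interpolation, $w=u^{\sigma+\delta}-u^\sigma$ is $O(|\delta|^{1/2})$ in $H^3$. So $V^\delta=w/\delta$ solves the linearized equation up to an error of size $|\delta|^{-1}\|w\|_{H^1}\|w\|_{H^3}\lesssim|\delta|^{1/2}$ in $H^1$. Thus $\|V^\delta-V^{\delta'}\|_{H^1}\lesssim|\delta|^{1/2}$ for $|\delta'|\sim|\delta|$. Interpolating with the bound $\|V^\delta\|_{H^m}\lesssim_m|\delta|^{-1}$, we see that $V^\delta$ converges in every $H^m$.
\end{proof}

We call $V=\pa_\sigma u^\sigma$ a \emph{variation} of $u^\sigma$.

\section{Smooth maps into an almost Hermitian manifold}\label{s3}

The main result of this section is the following.

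\begin{theo}\label{smooth}
Every regular initial map has a global regular solution, and
\begin{equation}\label{H2}
\|\psi(t)\|_{H^1}\le Ce^{C|t|}(1+\|\psi(0)\|_{H^1}).
\end{equation}
For $|t|\le T$, $k\ge1$ and every variation $V$,
\begin{equation}\label{Hk}
\|\psi(t)\|_{H^k}\le C'(1+\|\psi(0)\|_{H^k}),\qquad\|V(t)\|_{H^1}\le C'\|V(0)\|_{H^1},
\end{equation}
where $C'$ depends only on $N$, $k$, $T$ and $\|\psi(0)\|_{H^1}$.
\end{theo}

Let $u$ be a regular solution. Throughout this section $\Lambda\ge2$ is an upper bound for $\|\psi\|_{H^1}$ on the time interval considered, and $P=P(t)=1+\|\psi(t)\|_\infty$. By (\ref{ut}), (\ref{eq}) and the Sobolev inequality,
\begin{equation}\label{basic}
P^2+\|u_t\|_2+\|\cC(\psi)\|_2+\|F\|_1+\|\cL\psi\|_1\lesssim\Lambda,\qquad\|F\|_2+\|\cL\psi\|_2\lesssim\Lambda P .
\end{equation}

\subsection{A normal form}
In this subsection $M$ may also be any circle of length at least $2\pi$, and the constants do not depend on the length. Write $f_s=e^{sD^2}f$ and define
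\[
B(f,g)=i\int_0^\infty e^{-s}\,e^{sD^2}\cN(Df_s,g_s)\,ds .
\]
Substitute $D_tf=iD^2f+\cL f$, and likewise for $g$. By the antilinearity in (\ref{alg}), the terms containing $iD^2$ in $\cL[e^{sD^2}\cN(Df_s,g_s)]$ add up to $-i\pa_s[e^{sD^2}\cN(Df_s,g_s)]$. Integration by parts in $s$ gives
\begin{equation}\label{nf}
\cL B(f,g)=-\cN(Df,g)+B(\cL f,g)+B(f,\cL g)+B'(f,g).
\end{equation}
Here $B'$ consists of $-iB$, the term in which $D_t$ falls on the tensor $\cN$, and the three terms containing $[D_t,e^{sD^2}]$ or $[D_t,De^{sD^2}]$.

\begin{lem}\label{B}
The following estimates hold.
\begin{itemize}
\item[(a)] $|\la B(f_1,f_2),f_3\ra|\lesssim\|f_a\|_1\|f_b\|_2\|f_c\|_2$ whenever $\{a,b,c\}=\{1,2,3\}$.
\item[(b)] $|\la B(f,g),Dq\ra|\lesssim\|f\|_2\|g\|_\infty\|q\|_2$.
\item[(c)] $\|B(Df,g)\|_2+\|B(g,Df)\|_2\lesssim\|f\|_2\|g\|_{H^1}$.
\item[(d)] $\|B(f,g)\|_2\lesssim\|f\|_2\|g\|_2$. The part of the integral with $s\le\delta\le1$ obeys this bound with an extra factor $\delta^{1/4}$.
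\item[(e)] $\|B'(f,g)\|_2\lesssim\Lambda\|f\|_2\|g\|_2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $f_s^*$ be the convolution of $|f|$ with $s^{-1/2}e^{-y^2/8s}$, so that $|D^jf_s|\lesssim s^{-j/2}f_s^*$. We have $\|f_s^*\|_p\lesssim\|f\|_p$ and $\|f^*_s\|_\infty\lesssim(1+s^{-1/4})\|f\|_2$, and these give (d). The embedding $L^2\subset B^{-1/2}_{\infty,2}$, applied to $|f|$, reads
\[
\int_0^\infty e^{-s}s^{-1/2}\|f_s^*\|_\infty^2\,ds\lesssim\|f\|_2^2 .
\]
Placing $(f_a)^*_s$ in $L^1$ and the other two factors in $L^\infty$ gives (a). Part (b) follows from $\int_0^\infty\|Df_s\|_2^2\,ds\le\|f\|_2^2$.

In (c), the integrand of $B(g,Df)$ is $O(e^{-s}(1+s^{-3/4})\|f\|_2\|g\|_{H^1})$ in $L^2$. For $\la B(Df,g),q\ra$ we integrate by parts once in $x$. If the derivative falls on $q_s$, we use (b). If it falls on $g_s$ or on $\cN$, where $\|D\cN\|_2\lesssim1$, we again get an integrand of size $e^{-s}(1+s^{-3/4})$.

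For (e), the term with $D_t\cN$ is treated as in (a), using $\|D_t\cN\|_2\lesssim\Lambda$. By (\ref{comm}) and (\ref{basic}),
\[
|[D_t,D^je^{sD^2}]f|\lesssim\Lambda(1+\sqrt s)s^{-j/2}f_s^* ,
\]
so the commutator terms are treated as in (d).
\end{proof}

\begin{lem}\label{higher}
If $\|\psi\|_{H^1}\le\Lambda$ on $[0,T]$, then on this interval, for every $k\ge1$ and every variation $V$,
\[
\|\psi(t)\|_{H^k}\le C_ke^{C_{k,\Lambda}t}(1+\|\psi(0)\|_{H^k}),\qquad
\|V(t)\|_{H^1}\le C_\Lambda e^{C_\Lambda t}\|V(0)\|_{H^1}.
\]
The constant $C_k$ does not depend on $\Lambda$.
\end{lem}

\begin{proof}
In this proof implicit constants may depend on $\Lambda$. Put $\psi_j=D^j\psi$ and $\Psi=1+\|\psi\|_{H^k}$. Differentiating (\ref{eq}) gives
\[
\cL\psi_j=\sum_l\binom jl\cN(D\psi_l,\psi_{j-l})+\rho_j .
\]
Here $\rho_j$ is a sum of terms $S(\psi_{j_1},\dots,\psi_{j_m})$ with $m\ge3$ and $\sum j_a\le j$. The Gagliardo--Nirenberg inequalities give
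\[
\|\rho_k\|_2\lesssim\Psi,\qquad\|\cL\psi_j\|_1\lesssim\|\psi\|_{H^{j+1}} .
\]
They also show that $\cL\psi_k=Df+g$, where $f=D^{k-1}\cL\psi$ and $g=[D_t,D^k]\psi$ are $O(\Psi)$ in $L^2$. Let
\[
\tilde\psi_k=\psi_k+\sum_l\binom kl B(\psi_l,\psi_{k-l}).
\]
By (\ref{nf}) the terms with $\cN$ cancel in $\cL\tilde\psi_k$. We estimate the terms $B'$ by (e), the terms containing $\cL\psi_j$ with $j<k$ by (a), and those containing $\cL\psi_k$ by (c) and (d). The interpolation inequalities
\[
\|\psi_l\|_2\|\psi_{k-l}\|_2\le\|\psi\|_2\|\psi_k\|_2,\qquad
\|\psi\|_{H^{j+1}}\|\psi\|_{H^{k-j}}\lesssim\Psi\quad(0\le j<k)
\]
then give $\frac d{dt}\|\tilde\psi_k\|_2\le\|\cL\tilde\psi_k\|_2\lesssim\Psi$.

Now split the integral defining $B(\psi_l,\psi_{k-l})$ at $s=\delta$. By (d) its norm is at most $C\delta^{1/4}\|\psi_k\|_2+C_\delta$, with constants independent of $\Lambda$. So $1+\|\tilde\psi_k\|_2\sim\Psi$ uniformly in $\Lambda$, and Gronwall's inequality gives the first claim.

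For the second, let $W=D_\sigma\psi=DV+S(V,\psi)$. Apply $D_\sigma$ to (\ref{eq}), using $[D_\sigma,D]=R(V,\psi)$ and $[D_\sigma,D_t]=R(V,u_t)$. This gives
\[
\cL W=\cN(DW,\psi)+\cN(D\psi,W)+\rho,
\]
where $\rho$ is a sum of terms $S(V,D\psi,\psi)$, $S(DV,\psi,\psi)$ and $S(V,\psi,\psi,\psi)$. Thus $\|\rho\|_1+\|\rho\|_2\lesssim\|V\|_{H^1}$. Also $\cL W=D(\cN(W,\psi))+g$ with $\|g\|_1\lesssim\|V\|_{H^1}$.

Let $\tilde W=W+B(W,\psi)+B(\psi,W)$. By (\ref{nf}) and (a), (c), (e), we have $\|\cL\tilde W\|_2\lesssim\|V\|_{H^1}$. Splitting at $s=\delta$ as before shows that $\|\tilde W\|_2+\|V\|_2\sim\|V\|_{H^1}$. Finally, (\ref{ut}) gives
\[
D_tV=iDW+O(|W||\psi|+|V||D\psi|+|V||\psi|^2).
\]
After one integration by parts this yields $\frac d{dt}\|V\|_2^2\lesssim\|V\|_{H^1}^2$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{Estimates on short time intervals}
Let again $M=\R$ or $S^1$. Let $I=[t_0,t_1]$ with $|I|\le c/\Lambda$, where $c$ is so small that Lemma \ref{gauge} applies, and work in the frame of that lemma. Put $\cL_0=\pa_t-i\pa_x^2$ and
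\[
\|f\|_{X(I)}=\inf_{t\in I}\|f(t)\|_2+\|\cL_0f\|_{L^1(I,L^2)} .
\]
We use two linear estimates. The first is the Strichartz estimate $\|f\|_{L^4(I,L^\infty(\R))}\lesssim\|f\|_{X(I)}$; see \cite{Ca}. The second is due on the line to Ozawa and Tsutsumi \cite{OT}. If $\nu\ge1$, $|I'|\le1/\nu$, and $f,g$ have frequencies $O(\nu)$, then
\begin{equation}\label{bil}
\|f\bar g\|_{L^2(I',H^{1/2})}\lesssim\|f\|_{X(I')}\|g\|_{X(I')} .
\end{equation}

To prove (\ref{bil}) we may assume, by Duhamel's formula, that $f$ and $g$ are free solutions, with Fourier coefficients $a_m$ and $b_m$. On the circle the $k$-th coefficient of $f\bar g$ has modulus $|\sum_me^{-2ikmt}a_{m+k}\bar b_m|$. For $k\neq0$ its square has integral over $I'$ at most
\[
C(|I'|+|k|^{-1})\sum_m|a_{m+k}|^2|b_m|^2 .
\]
Multiply by $|k|\lesssim\nu$ and sum over $k$. On the line, Plancherel's theorem in $t$ gives the same bound without the term $|I'|$. In both cases the frequencies $|k|\le1$ are trivial.

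\begin{lem}\label{short}
We have $\int_IP^4dt\lesssim1$. Moreover, let $\alpha,\alpha'\in C_c^\infty(\R)$ with $0\notin\operatorname{supp}\alpha$. For dyadic $\nu\ge1$ let $f=\alpha(-i\pa_x/\nu)\psi$ and $g=\alpha'(-i\pa_x/\nu)\psi$, and put
\[
\beta_\nu=\sup_y\|f\otimes\overline{g(\cdot+y)}\|^2_{L^2(I,H^{1/2})}.
\]
Then $\sum_\nu\nu\beta_\nu\lesssim\Lambda$.
\end{lem}

\begin{proof}
Let $B=B(\psi,\psi)$ and $\tilde\psi=\psi+B$. Lemma \ref{B} gives $\|B\|_\infty+\|B\|_2\lesssim1$ and $\|B\|_{H^1}\lesssim P$. Together with (\ref{nf}) and (\ref{basic}), it also gives $\|\cL\tilde\psi\|_2\lesssim\Lambda$. Since $\|A\|_\infty\lesssim\Lambda$ and $|\Theta|\le1$, we obtain
\[
\|\tilde\psi\|_2\lesssim1,\qquad\|\tilde\psi\|_{H^1}+\|\cL_0\tilde\psi\|_2\lesssim\Lambda,\qquad\|\tilde\psi\|_{X(I)}\lesssim1 .
\]
If $M=S^1$, the same bounds hold on $\R$ for the product of $\tilde\psi$ with a fixed cutoff function equal to one on a period. The Strichartz estimate now gives the first claim.

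Define $\tilde f,\tilde g$ like $f,g$, with $\tilde\psi$ in place of $\psi$. Replacing first $g$ by $\tilde g$ and then $f$ by $\tilde f$ produces two errors. All the products have frequency $O(\nu)$, so these errors contribute to $\sum\nu\beta_\nu$ at most
\[
C\int_I\big(\|\psi\|_{H^1}^2\|B\|_\infty^2+\|B\|_{H^1}^2\|\tilde\psi\|_\infty^2\big)dt\lesssim\Lambda .
\]

For the main term we use (\ref{bil}) and $\|\tilde g\|_{X(I')}\lesssim1$. If $\nu\le1/|I|$, take $I'=I$. The bound is $\|\tilde f(t_0)\|_2^2+\nu^{-1}\int_I\|\cL_0\tilde f\|_2^2$. If $\nu>1/|I|$, cut $I$ into intervals $I'$ with $1/2\nu\le|I'|\le1/\nu$, and bound the infimum in $\|\tilde f\|_{X(I')}$ by an average. The bound is then $\int_I(\nu\|\tilde f\|_2^2+\nu^{-1}\|\cL_0\tilde f\|_2^2)$. Multiplying by $\nu$ and summing gives
\[
C\|\tilde\psi(t_0)\|_{H^{1/2}}^2+C\int_I\big(\|\tilde\psi\|_{H^1}^2+\|\cL_0\tilde\psi\|_2^2\big)dt\lesssim\Lambda. \qedhere
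\]
\end{proof}

\subsection{The modified energy}
Write $\psi^j=D^je^{sD^2}\psi$ and define
\[
\cE=\tfrac12\|D\psi\|_2^2+\la DB(\psi,\psi),D\psi\ra
=\tfrac12\|D\psi\|_2^2-\int_0^\infty e^{-s}\la i\cN(\psi^1,\psi^0),\psi^2\ra\,ds .
\]
By Lemma \ref{B}(b),
\begin{equation}\label{coer}
\big|\cE-\tfrac12\|D\psi\|_2^2\big|\lesssim P\Lambda\lesssim\Lambda^{3/2}.
\end{equation}

\begin{lem}\label{incr}
If $|t_1-t_0|\le c/\Lambda$, then $|\cE(t_1)-\cE(t_0)|\lesssim\Lambda$.
\end{lem}

\begin{proof}
Call a term \emph{negligible} if it is $O(\Lambda^2+\Lambda P^4)$. By Lemma \ref{short}, the integral of such a term over $I$ is $O(\Lambda)$. In particular $\Lambda P^3\log\Lambda$ is negligible.

\smallskip
\emph{Step 1: reduction to a quartic expression.} Put $G=\cN(D\psi,\psi)$. Then
\[
\frac d{dt}\tfrac12\|D\psi\|_2^2=\la F\psi,D\psi\ra+\la D\cC(\psi),D\psi\ra-\la G,D^2\psi\ra .
\]
In the first two terms, the parts that are quintic in $\psi$ are $O(\Lambda P^3)$. To differentiate the cubic part of $\cE$ we use
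\[
D_t\psi^j=i\pa_s\psi^j+D^je^{sD^2}(G+\cC(\psi))+[D_t,D^je^{sD^2}]\psi .
\]
By (\ref{alg}), the terms $i\pa_s\psi^j$ contribute
\[
-\int_0^\infty e^{-s}\pa_s\la\cN(\psi^1,\psi^0),\psi^2\ra\,ds=\la G,D^2\psi\ra+O(\Lambda P).
\]
This cancels the cubic term above. By the proof of Lemma \ref{B}(b), the terms with $\cC(\psi)$ contribute $O(\Lambda P^3)$. So does the part $iK_\psi\psi$ of $u_t$ in $D_t\cN$.

Write $D^je^{sD^2}=\int\gamma_s^j(y)\tau_y\,dy$, so that $\int|y\gamma^j_s(y)|dy\lesssim s^{(1-j)/2}$. Put
\[
G^j=\int\gamma_s^j(y)\,\cN(\tau_yD\psi,\tau_y\psi)\,dy ,
\]
where $\cN$ is evaluated at $u(x)$. We have $|\tau_y\cN-\cN|\lesssim|y|P$. By (\ref{comm}) we also have $\|[D_t,\tau_y]\psi\|_2\le|y|\,\|F\|_2P$. Hence
\[
\|D^je^{sD^2}G-G^j\|_2+\|[D_t,D^je^{sD^2}]\psi\|_2\lesssim s^{(1-j)/2}\Lambda P^2 .
\]
Of the two remaining factors, at least one is $\psi^l$ with $l\ge1$. We estimate it by $\|\psi^l\|_2\lesssim s^{-l/2}\min(1,\Lambda\sqrt s)$, and the other by $\|\psi^{l'}\|_\infty\lesssim s^{-l'/2}P$. As $j+l+l'=3$, these errors contribute at most
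\[
C\Lambda P^3\int_0^\infty e^{-s}\min(1,\Lambda\sqrt s)\,\frac{ds}s\lesssim\Lambda P^3\log\Lambda .
\]
So, up to negligible terms, $d\cE/dt$ equals
\begin{align*}
\cQ={}&\la R(iD\psi,\psi)\psi,D\psi\ra+\la d\cC_\psi(D\psi),D\psi\ra\\
&-\int_0^\infty e^{-s}\Big\{\la i(D_{iD\psi}\cN)(\psi^1,\psi^0),\psi^2\ra+\la i\cN(G^1,\psi^0),\psi^2\ra\\
&\hspace{6em}+\la i\cN(\psi^1,G^0),\psi^2\ra+\la i\cN(\psi^1,\psi^0),G^2\ra\Big\}ds ,
\end{align*}
where $d\cC_\psi$ is the derivative of $\cC$ along the fiber.

\smallskip
\emph{Step 2: the symbol of $\cQ$.} At each time write $\psi=\sum_\xi\psi_\xi$ with $D\psi_\xi=i\xi\psi_\xi$; on the line the sum is an integral. Let $S$ be a complex-valued $4$-tensor of type $\epsilon\in\{\pm1\}^4$. This means that $S$ is linear in the $a$-th slot if $\epsilon_a=1$ and antilinear if $\epsilon_a=-1$. Call $S$ \emph{balanced} if $\sum\epsilon_a=0$. For a function $b$ on $\R^4$ put
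\[
\cT(S,b)=\int_M\sum_{\xi_1,\dots,\xi_4}b(\xi)\,S(\psi_{\xi_1},\dots,\psi_{\xi_4})\,dx .
\]
If $b(\xi)=\int e^{i\sum\epsilon_a\xi_ay_a}d\mu(y)$, then
\begin{equation}\label{kernel}
\cT(S,b)=\int d\mu(y)\int_MS(\tau_{y_1}\psi,\dots,\tau_{y_4}\psi)\,dx .
\end{equation}
We write $\|b\|_\cA=\int(1+|y|)\,d|\mu|$. This norm is submultiplicative.

Carrying out the integrals in $s$, we find that $\cQ$ is a finite sum $\Re\sum_l\cT(S_l,m_l)$. Each $m_l$ is either a real quadratic form, or is of the form
\[
\frac{\ell(\xi)\,p(\eta)}{1+|\eta|^2},\qquad\eta=(\xi_1,\xi_2,\xi_3)\ \text{ or }\ \eta=(\xi_1+\xi_2,\xi_3,\xi_4),
\]
with $\ell$ a real linear form and $p$ a real cubic form. For instance, the term with $G^1$ has $\ell=\xi_1$ and $p=(\xi_1+\xi_2)\xi_4^2$. The part of $p(\eta)/(1+|\eta|^2)$ with $|\eta|\sim\nu'\ge1$ has $\cA$-norm $O(\nu')$, and the part with $|\eta|\lesssim1$ has $\cA$-norm $O(1)$. Summing over dyadic $\nu'\lesssim\nu$ gives
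\begin{equation}\label{Anorm}
\|m_l\,\phi(\cdot/\nu)\|_\cA\lesssim\nu^2\qquad\text{for }\phi\in C_c^\infty(\R^4),\ \nu\ge1 .
\end{equation}

We claim that, with $\mathbf 1=(1,1,1,1)$,
\begin{equation}\label{diag}
\Re\sum_{l\ \mathrm{balanced}}m_l(\xi\mathbf 1)\,S_l(X,X,X,X)=0\qquad\text{for all }\xi\in\R,\ X\in TN .
\end{equation}
The left side is obtained by evaluating the density of $\cQ$ on a wave with $D\psi=i\xi\psi$ and value $e^{i\vartheta}X$, and then averaging over $\vartheta$. We go through the six terms of $\cQ$.

The first vanishes because $iD\psi=-\xi\psi$. The second equals $\xi^2h(\pa_\vartheta\cC(\psi),\pa_\vartheta\psi)$. Its average is that of $\xi^2h(\cC(\psi),\psi)$, which is zero. The third has no balanced part, by the antilinearity of $\cN$.

For such a wave $G^j=(-2i\xi)^je^{-4s\xi^2}G$. So the last three terms are real multiples of
\[
h(i\cN(G^1,\psi),\psi),\qquad h(i\cN(D\psi,G),\psi)=-h(G,iG),\qquad h(iG,G).
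\]
All three vanish, since $i\cN(Y,\cdot)=\cN(-iY,\cdot)$ is skew. This proves (\ref{diag}).

\smallskip
\emph{Step 3: decomposition of the symbol.} Write $1=\phi_0(\xi)+\sum_{\nu\ge\nu_0}\phi(\xi/\nu)$. Here $\nu$ is dyadic, $\nu_0$ is a large constant, $\phi_0\in C_c^\infty$, and $\phi$ is radial and supported in an annulus. The part with $\phi_0$ is $O(\|\psi\|_4^4)$, which is negligible.

Every point $\xi\ne0$ satisfies one of the following conditions.
\begin{itemize}
\item[(i)] $\epsilon\cdot\xi\ne0$.
\item[(ii)] The indices can be split into two pairs with $\xi_a\ne\xi_b$ and $\xi_c\ne\xi_d$.
\item[(iii)] All $\xi_a\ne0$, and $\Omega(\xi):=\sum\epsilon_a\xi_a^2\ne0$.
\item[(iv)] All $\xi_a$ are equal, and $\epsilon$ is balanced.
\end{itemize}
Indeed, if (i) and (ii) fail, then three coordinates have a common value $z$. The fourth is $\xi_d=-\epsilon_dqz$, where $q$ is the sum of the other three signs. Since $q$ is odd, all coordinates are nonzero. Moreover $\Omega=q(1+\epsilon_dq)z^2$, which vanishes only in case (iv).

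Let $\bar\xi$ be the mean of the $\xi_a$. For the balanced terms we split off $\phi^{\rm d}=\phi\,\chi(|\xi-\bar\xi\mathbf 1|)$, where $\chi$ is a cutoff to a small neighborhood of zero. Both $\phi^{\rm d}$ and $\bar\xi$ are symmetric in the four variables. So by (\ref{diag}) and polarization, we may replace each balanced $m_l$ by $m_l(\xi)-m_l(\bar\xi\mathbf 1)$ in this part without changing the sum over $l$.

Now use a fixed finite partition of unity in $\xi/\nu$. It remains to consider symbols $b_\nu$ supported in $\nu$ times a small box, where either one of (i)--(iii) holds throughout the box, or $b_\nu$ is a piece of the modified diagonal part. Let $c_\nu(t)$ be the $L^2$ norm of the part of $\psi$ with $|\xi|\sim\nu$. Then $c_\nu\lesssim\min(1,\Lambda/\nu)$. Hence $\sum c_\nu\lesssim\log\Lambda$ and $\sum c_\nu^2\lesssim1$.

\smallskip
\emph{Step 4: the four cases.} In case (i), two integrations by parts in $x$ give
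\[
\cT(S,b_\nu)=-\cT\big(D^2S,\,b_\nu/(\epsilon\cdot\xi)^2\big).
\]
The new symbol is bounded in $\cA$, and $\|D^2S\|_2\lesssim\Lambda$. At least one factor has frequency comparable to $\nu$, and we place it in $L^2$. This gives the bound $\Lambda P^3c_\nu$, whose sum is negligible.

In case (iii) let $b=b_\nu/\Omega$, so that $\|b\|_\cA\lesssim1$. Differentiating (\ref{kernel}) in time gives
\[
\frac d{dt}\cT(S,b)=-i\cT(S,b_\nu)+O(\Lambda P^3c_\nu).
\]
The error comes from $D_tS$, from $\cL\psi$ and from $[D_t,\tau_y]\psi$. By (\ref{basic}) and (\ref{comm}) these have $L^2$ norms $O(\Lambda)$, $O(\Lambda P)$ and $O(\Lambda(1+|y|))$. In each error term one of the untouched factors is placed in $L^2$ and contributes $c_\nu$. The errors have a negligible sum. The boundary terms satisfy $\sum_\nu|\cT(S,b)|\lesssim P^2\sum c_\nu^2\lesssim\Lambda$.

In the other two cases we use the frame of Lemma \ref{gauge}. There $\tau_yf=e^{iy\Theta}f(\cdot+y)$, and $\psi_\xi$ has Fourier frequencies within distance $1$ of $\xi$. As $\nu_0$ is large, in (\ref{kernel}) we may replace the $a$-th copy of $\psi$ by $f_a=\alpha_a(-i\pa_x/\nu)\psi$. Here $\alpha_a$ equals one near the $a$-th side of the box and is supported close to it. The unitary matrices $e^{iy\Theta}$ do not depend on $x$ and do not affect any norm.

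In case (ii), the products $f_a\otimes\bar f_b$ and $f_c\otimes\bar f_d$ have frequency comparable to $\nu$, and so do those formed from translates. Their $L^2$ norms are therefore bounded by $C\nu^{-1/2}$ times their $H^{1/2}$ norms. In each pair one of the two cutoffs is supported away from zero. So (\ref{Anorm}) gives
\begin{equation}\label{last}
\int_I|\cT(S,b_\nu)|\,dt\lesssim\nu\,(\beta_\nu\beta_\nu')^{1/2},
\end{equation}
where $\beta_\nu$ and $\beta'_\nu$ are the quantities of Lemma \ref{short} for the two pairs.

In the diagonal case $|\eta|\sim\nu$, so $\nu^{-2}m_l(\nu\,\cdot)$ is uniformly smooth near the box. The differences $\xi_a-\xi_b$ with $\epsilon_a=-\epsilon_b=1$ span the linear forms that vanish on the diagonal. By Taylor's formula, $b_\nu$ is thus a sum of terms $(\xi_a-\xi_b)\tilde b$ with $\|\tilde b\|_\cA\lesssim\nu$. The factor $\xi_a-\xi_b$ amounts to applying $-iD$ to $f_a\otimes\bar f_b$.

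In our frame $S$ is bounded and $\|\pa_xS\|_2\lesssim1$. So multiplication by $S$ is bounded on $L^2$ and on $H^1$, hence on $H^{1/2}$. Therefore
\[
\Big|\int_MS\cdot D(f_a\otimes\bar f_b)\otimes(f_c\otimes\bar f_d)\,dx\Big|\lesssim\|f_a\otimes\bar f_b\|_{H^{1/2}}\|f_c\otimes\bar f_d\|_{H^{1/2}},
\]
and likewise for translates. This gives (\ref{last}) again. By Lemma \ref{short}, the sum of (\ref{last}) over $\nu$ is $O(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
On circles, Theorem \ref{chihara} and Lemma \ref{higher} give a regular solution that persists as long as $\|\psi\|_{H^1}$ stays bounded. By Lemma \ref{higher} with $k=1$ and a continuity argument, it exists for a time that depends only on $\|\psi(0)\|_{H^1}$. On that time interval all its Sobolev norms obey bounds independent of the length of the circle.

For a regular map $u_0$ on $\R$, close up $u_0|_{[-L,L]}$ on an extra unit interval, with all derivatives bounded uniformly in $L$. Solve on the resulting circles and let $L\to\infty$. A subsequence converges to a regular solution on the line, again for a time that depends only on $\|\psi(0)\|_{H^1}$.

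Now let $u$ be regular on $[0,\delta]$, and take $\Lambda=2+\sup_{[0,\delta]}\|\psi\|_{H^1}$. Apply Lemma \ref{incr} on $O(1+\delta\Lambda)$ subintervals and use (\ref{coer}). This gives
\[
\Lambda^2\lesssim1+\|\psi(0)\|_{H^1}^2+\Lambda^{3/2}+\delta\Lambda^2 .
\]
If $\delta$ is smaller than a constant determined by the energy, then $\Lambda\lesssim1+\|\psi(0)\|_{H^1}$. Iteration gives (\ref{H2}), and hence global existence. The bounds (\ref{Hk}) follow from Lemma \ref{higher}.
\end{proof}

\section{Smooth maps into a K\"ahler manifold}\label{s4}

In this section all constants depend on the solution through its energy alone. We begin with the linear estimate.

\begin{lem}\label{L4}
Let $0<T\le1$. Let $\Theta(t)$ be a continuous family of Hermitian matrices with $|\Theta|\le1$, and with $\Theta=0$ if $M=\R$. If
\[
\pa_tV-i(\pa_x+i\Theta)^2V=f_1+f_2\qquad\text{on }[0,T]\times M,
\]
then
\[
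\|V\|_{L^\infty L^2}+T^{-1/8}\|V\|_{L^4_{t,x}}\lesssim\|V(0)\|_2+\|f_1\|_{L^1L^2}+T^{1/8}\|f_2\|_{L^{4/3}_{t,x}} .
\]
\end{lem}

\begin{proof}
The propagator is unitary. By duality, Minkowski's inequality and the Christ--Kiselev lemma \cite{CK}, it suffices to prove the $L^4$ bound when $f_1=f_2=0$. On the line it follows from the $L^8_tL^4_x$ Strichartz estimate \cite{Ca}.

On the circle write $V=\sum_mv_m(t)e^{imx}$. Then $v_m'=-i(m+\Theta)^2v_m$, so $a_m=|v_m|$ is constant. The $k$-th Fourier coefficient of $|V|^2$ is $\varrho_k=\sum_m(v_{m+k},v_m)$, where $(\cdot,\cdot)$ is the Hermitian product. Since $\Theta$ is Hermitian,
\[
\frac d{dt}(v_{m+k},v_m)=-i(2mk+k^2)(v_{m+k},v_m)-2ik(\Theta v_{m+k},v_m).
\]
Hence $\varrho_k=e^{-ik^2t}\sum_me^{-2imkt}g_m(t)$, with $|g_m|\le a_{m+k}a_m$ and $|g_m'|\le2|k|a_{m+k}a_m$.

Let $k\ne0$, and let $I'$ be an interval of length at most $\pi/|k|$ with left endpoint $t'$. Write $g_m(t)=g_m(t')+\int_{t'}^tg_m'$. The functions $e^{-2imkt}$ are orthogonal over a period $\pi/|k|$, so Minkowski's inequality gives
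\[
\|\varrho_k\|_{L^2(I')}\lesssim|k|^{-1/2}\Big(\|g(t')\|_{\ell^2}+\int_{I'}\|g'\|_{\ell^2}\Big)
\lesssim|k|^{-1/2}\Big(\sum_ma_{m+k}^2a_m^2\Big)^{1/2}.
\]
Therefore $\int_0^T|\varrho_k|^2\lesssim(T+|k|^{-1})\sum_ma_{m+k}^2a_m^2$. Use this for $|k|>T^{-1/2}$, and use $|\varrho_k|\le\sum a_m^2$ for the other $k$. Summing gives $\|V\|_{L^4_{t,x}}^4\lesssim T^{1/2}\|V(0)\|_2^4$.
\end{proof}

For a skew-Hermitian endomorphism $Z$ of $u^*TN$, put
\[
D_t'=D_t+Z,\qquad\cL'=D_t'-iD^2,\qquad F'=[D_t',D]=F-DZ .
\]

\begin{lem}\label{cubic}
Let $u$ be a regular solution with almost Hermitian target. Assume that $|\cL'\psi|+|F'|\lesssim|\psi|^3$ for some $Z$. Then there is $T_0>0$ such that on $[0,T]\times M$, for $T\le T_0$,
\[
\|\psi\|_{L^4_{t,x}}\lesssim T^{1/8},\qquad\|F'\|_{L^1_{t,x}}\lesssim T^{3/4}.
\]
Moreover, every regular section $V$ with $|\cL'V|\lesssim|\psi|^2|V|$ satisfies $\|V(t)\|_2\lesssim\|V(0)\|_2$ for $0\le t\le T_0$.
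\end{lem}

\begin{proof}
Let $y(T)=\|\psi\|_{L^4([0,T]\times M)}$, and suppose that $y(T)\le1$. By H\"older's inequality and conservation of energy, $\|F'\|_{L^1_{t,x}}\lesssim T^{1/2}y^2$. For small $T$ we may thus apply Lemma \ref{gauge} to $(D_t',D)$, and $\|A\|_{L^1L^\infty}\lesssim T^{1/2}$. Apply Lemma \ref{L4} with $f_1=-AV$ and $f_2=\cL'V$. Both terms can be absorbed for small $T$, and we get
\[
\|V\|_{L^\infty L^2}+T^{-1/8}\|V\|_{L^4_{t,x}}\lesssim\|V(0)\|_2 .
\]
The choice $V=\psi$ gives $y(T)\lesssim T^{1/8}$. A continuity argument removes the assumption $y(T)\le1$.
\end{proof}

\begin{theo}\label{kahler}
If $N$ is K\"ahler, then every regular solution and every variation satisfy
\[
\int_{-T}^T\|\psi\|_4^4\,dt\le C(1+T),\qquad\|V(t)\|_2\le Ce^{C|t|}\|V(0)\|_2 .
\]
\end{theo}

\begin{proof}
Here $D=\nabla$. So $\cL\psi=0$, $F=R(iD\psi,\psi)$, and $\cL V=iR(V,\psi)\psi$. As in \cite{CSU,RRS}, we use that $R(iX,Y)$ is symmetric in $X$ and $Y$. With $Z=\frac12R(i\psi,\psi)$, this gives $F-DZ=S(\psi,\psi,\psi)$. Now apply Lemma \ref{cubic} on successive intervals of length $T_0$.
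\end{proof}

\section{Rough initial maps}\label{s5}

We prove Theorems \ref{main1} and \ref{main2} together. Let $r=1$ for the first and $r=0$ for the second. Write $\Phi_t$ for the flow on regular maps, and $\Pi$ for the nearest point projection onto $N$. Let $\rho_\ep$ be a mollifier with $\hat\rho\in C_c^\infty$ equal to one near zero. When $\|u_x\|_\infty$ is bounded, the covariant and Euclidean Sobolev norms are equivalent in the form needed for (\ref{Hk}).

\smallskip
\emph{Lipschitz dependence.} We claim that for regular $u_0,v_0$ and $|t|\le T$,
\begin{equation}\label{lip}
\|\Phi_tu_0-\Phi_tv_0\|_{H^r}\le C\|u_0-v_0\|_{H^r},
\end{equation}
where $C$ depends only on $T$ and on the $H^r$ norms of $\pa_xu_0$ and $\pa_xv_0$.

If $\|u_0-v_0\|_2$ is small, then so is $\|u_0-v_0\|_\infty$. Put $u_0^\sigma=\Pi((1-\sigma)u_0+\sigma v_0)$. Then $\pa_xu^\sigma_0$ is bounded in $H^r$, and $\|\pa_\sigma u_0^\sigma\|_{H^r}\lesssim\|u_0-v_0\|_{H^r}$. We integrate in $\sigma$ the bound for variations from Theorem \ref{smooth} or Theorem \ref{kahler}; Lemma \ref{param} justifies this.

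For the remaining case, note that $u_t=\pa_x(\cJ(u)u_x)+O(|u_x|^2)$ is bounded in $H^{-1}$ in terms of the energy. Interpolating with the energy gives
\begin{equation}\label{holder}
\|\Phi_tu_0-u_0\|_2\lesssim|t|^{1/2}+|t| .
\end{equation}
This implies (\ref{lip}) when $\|u_0-v_0\|_2$ is not small. For $r=0$ the constant in (\ref{lip}) is $Ce^{CT}$. By density, $\Phi_t$ and (\ref{lip}) extend to $H^{r+1}(M,N)$.

\smallskip
\emph{Existence and continuity for $k\ge2$.} We use the argument of Bona and Smith \cite{BS}, with frequency envelopes \cite{Ta}. For large $j$ let $u_0^j=\Pi(\rho_{2^{-j}}*u_0)$ and $u^j(t)=\Phi_tu_0^j$. Put
\[
c_j=2^{-j}+\sum_l2^{-|j-l|}\|\Delta_l\pa_xu_0\|_{H^{k-1}},
\]
where the $\Delta_l$ are Littlewood--Paley projections. Then $(c_j)\in\ell^2$, and at $t=0$
\[
\|u^{j+1}-u^j\|_{H^1}\lesssim2^{-j(k-1)}c_j,\qquad\|\pa_xu^j\|_{H^k}\lesssim2^jc_j .
\]
By (\ref{lip}) and (\ref{Hk}) these bounds persist for $|t|\le T$. They imply, by almost orthogonality, that $\sum_{l\ge j}(u^{l+1}-u^l)$ converges in $C([-T,T],H^k)$, with norm $O((\sum_{l\ge j}c_l^2)^{1/2})$. The limit of $u^j$ is the required solution, and it inherits (\ref{H2}).

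Along a sequence of data that converges in $H^k$, these tails are uniformly small. For fixed $j$, the solution $u^j$ depends continuously on $u_0$ by (\ref{lip}), (\ref{Hk}) and interpolation. This proves continuous dependence.

\smallskip
\emph{Existence and continuity in the energy space.} Let $N$ be K\"ahler. Lower semicontinuity gives $E(\Phi_tu_0)\le E(u_0)$, and (\ref{lip}) gives $\Phi_{-t}\Phi_tu_0=u_0$. Hence the energy is conserved.

Suppose that $t_j\to t$ and $u_{0,j}\to u_0$ in $H^1$. Then $\Phi_{t_j}u_{0,j}\to\Phi_tu_0$ in $L^2$, by (\ref{lip}) and (\ref{holder}). The energies converge as well, so the convergence holds in $H^1$. Thus $\Phi$ is jointly continuous on $\R\times H^1(M,N)$. In particular we may pass to the limit in the equation. The $L^4$ bound follows from Theorem \ref{kahler}.

\smallskip
\emph{Uniqueness.} Let $v$ be a solution on $[0,T]$ in the stated uniqueness class. Put $w=\rho_\ep*v$, where the convolution is in $x$, and let $v^\ep=\Pi(w)$. The error $f^\ep=v^\ep_t-\cJ(v^\ep)v^\ep_{xx}$ equals
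\begin{multline*}
d\Pi(w)\big[\rho_\ep*(\cJ(v)v_{xx})-\cJ(v)w_{xx}\big]\\
+\big[d\Pi(w)\cJ(v)-\cJ(v^\ep)d\Pi(w)\big]w_{xx}-\cJ(v^\ep)\,d^2\Pi(w)(w_x,w_x).
\end{multline*}
We claim that $f^\ep\to0$ in $L^1([0,T],H^r)$.

The first bracket is a Friedrichs commutator (see \cite[Lemma II.1]{DL}). It tends to zero in $L^2$ when $v_x\in L^4$, and in $H^1$ when $v_x\in H^1$.

The second bracket is a smooth function of $(v,w)$ that vanishes for $w=v$. For $r=0$ we use $\|w-v\|_4\lesssim\ep\|v_x\|_4$ and $\ep\|w_{xx}\|_4\to0$. For $r=1$ we use $\|w-v\|_\infty\lesssim\ep^{3/2}$, $\|w_x-v_x\|_\infty\lesssim\ep^{1/2}$ and $\|w_{xxx}\|_2\lesssim\ep^{-1}$.

The last term converges in $H^r$ to $-\cJ(v)d^2\Pi(v)(v_x,v_x)$. This is zero, because the second fundamental form is normal to $N$. All three terms are dominated by $C\|v_x\|_4^2$ if $r=0$, and by a constant if $r=1$. The claim follows.

We conclude with Bressan's error formula \cite{Br}. The maps $v^\ep(t)$ are regular and Lipschitz in $t$, and $\|v^\ep_x\|_{H^r}$ is bounded uniformly in $\ep$. Let $y(t)=\Phi_{T-t}v^\ep(t)$. By (\ref{lip}),
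\[
\|y(t+\delta)-y(t)\|_{H^r}\le C\|v^\ep(t+\delta)-\Phi_\delta v^\ep(t)\|_{H^r}.
\]
So $y$ is Lipschitz, and $\|y'\|_{H^r}\le C\|f^\ep\|_{H^r}$ almost everywhere, with $C$ independent of $\ep$. Hence $\|v^\ep(T)-\Phi_Tv^\ep(0)\|_{H^r}\to0$, which means that $v(T)=\Phi_Tv(0)$. This proves Theorems \ref{main1} and \ref{main2}. \qed

\section{Maps of finite energy into an almost Hermitian manifold}\label{s6}

In this section we prove Theorem \ref{main3}.

\subsection{The target}
Near a circle, the target will be one of the implicitly defined orthogonal complex structures on flat space studied in \cite{BW}. On $\C^2$ put $j(a_1,a_2)=(-\bar a_2,\bar a_1)$. For $\omega=\omega_1+i\omega_2\in\C/2\pi\Z$ let
\[
L_\omega=e^{-i\omega}+e^{i\omega}j,\qquad J_\omega=L_\omega^{-1}\,i\,L_\omega .
\]
We have $L_\omega L_\omega^*=2\cosh2\omega_2$, so $J_\omega$ is an orthogonal complex structure on $\R^4$. Also
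\[
dL_\omega\,L_\omega^{-1}=-i\,d\omega\,(\tanh2\omega_2-\sech(2\omega_2)\,j).
\]
Give a vector $p$ the unitary coordinates $(2\cosh2\omega_2)^{-1/2}L_\omega p$. In these coordinates the flat connection is $D+K$, where
\begin{equation}\label{DK}
D=d+i\tanh(2\omega_2)\,d\omega_1,\qquad K=-i\sech(2\omega_2)\,d\omega\;j .
\end{equation}

Let $N$ be the flat torus $(\C\times\C^2\times\C^2)/(2\pi\Z)^{10}$, with coordinates $(\zeta,a,b)$. In a neighborhood $\mathcal U$ of the circle $\{\Im\zeta=0,\ a=b=0\}$, define $\omega$ close to $\zeta$ by the implicit equation
\begin{equation}\label{omega}
\omega-(L_\omega a)_1=\zeta-(L_\zeta b)_1 .
\end{equation}
On $\mathcal U$ put $J=i\oplus J_\omega\oplus J_\zeta$. After shrinking $\mathcal U$, extend $J$ to $N$ by deforming both subscripts to $\Re\zeta$ with a cutoff function.

The forms $d\zeta$, $L_\omega da$ and $L_\zeta db$ are of type $(1,0)$. Differentiating (\ref{omega}) shows that $d\omega$ is too. So (\ref{DK}) gives $K_{JX}=JK_X$, and $\cN=0$ on $\mathcal U$.

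We consider regular solutions with values in $\mathcal U$ and $\zeta(0,x)=x$. Since $\zeta_t=i\zeta_{xx}$, we have $\zeta\equiv x$. The connection $D$ is then trivial on the first and third blocks. Let $H=d^2\omega(\psi,\psi)$ be the Euclidean Hessian. From $u_t=Ju_{xx}$ we get $\omega_t=i(\omega_{xx}-H)$. So on the second block
\[
F=2i\sech^2(2\omega_2)\Im(\omega_t\bar\omega_x)=i\sech^2(2\omega_2)\big(\pa_x|\omega_x|^2-2\Re(H\bar\omega_x)\big).
\]
Thus Lemma \ref{cubic} applies, with $Z=i\sech^2(2\omega_2)|\omega_x|^2$ on this block and $Z=0$ on the others.

Apply Lemma \ref{gauge} to the scalar connection $(D_t',D)$ on the second block. There $\Theta$ is the scalar
\[
\theta(t)=\frac1{2\pi}\int_{S^1}\tanh(2\omega_2)\,\pa_x\omega_1\,dx .
\]
Its derivative is the mean of $F'/i$, that is,
\begin{equation}\label{theta}
\theta'=\int_{S^1}S(\psi,\psi,\psi)\,dx,
\end{equation}
where
\[
S(\psi,\psi,\psi)=-\frac1\pi\sech^2(2\omega_2)\Re(H\bar\omega_x)-\frac1{2\pi}|\omega_x|^2\pa_x\sech^2(2\omega_2).
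\]
At points where $\omega_2=0$ this reduces to $-\pi^{-1}\Re(H\bar\omega_x)$.

\subsection{The initial maps}
Let $\lambda$ range over $4,4^2,4^3,\dots$, and put $c_\lambda=\kappa\lambda^{-1/20}$, where $\kappa>0$ is a small constant. Let $b^*$ be the periodic function of mean zero with
\[
L_x\pa_xb^*=\sum_\lambda c_\lambda e^{i\lambda x}(1,i).
\]
It exists because $\pa_xb^*$ has only the nonzero frequencies $1\pm\lambda$. It lies in $H^s$ for $s<21/20$, and $\|b^*\|_{H^1}\lesssim\kappa$.

Let $b^\ep$ be the function obtained from a partial sum of the series, so long that $\|b^\ep-b^*\|_{H^1}\le\ep$. Define $a^\ep$ by $L_{x+i\ep}a^\ep=L_xb^\ep+(i\ep,0)$, and put
\[
u_0^\ep=(x,a^\ep,b^\ep),\qquad v_0^\ep=(x,b^\ep,b^\ep).
\]
Both maps are smooth and converge to $u^*=(x,b^*,b^*)$ in $H^s$, $s<21/20$. By (\ref{holder}) and the energy bound, both solutions stay in $\mathcal U$ for a time independent of $\ep$.

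In $\mathcal U$ the component $b$ solves $b_t=J_\zeta b_{xx}$, and $\omega=\zeta$ wherever $a=b$. So if $u^\ep=(x,a,b)$, then $v^\ep=(x,b,b)$ by uniqueness. From now on $\theta$ refers to $u^\ep$. Since $|\omega_2|\lesssim|a-b|$, we have
\[
|\theta(t)|\lesssim\|a-b\|_\infty\lesssim\|u^\ep(t)-v^\ep(t)\|_2^{1/2}.
\]
It therefore suffices to prove that $\theta(t)>t^{5/4}$ on an interval independent of $\ep$.

At $t=0$ we have $\omega=x+i\ep$. Thus $\theta(0)=\tanh2\ep$, and we may take the frame of Lemma \ref{gauge} to agree at $t=0$ with the one used in (\ref{DK}).

\subsection{The equation for the holonomy}
Let $\psi^\ell$ solve the homogeneous equation of Lemma \ref{L4}, with the coordinates of $u^*_x$ as initial data. It is bounded, because $\sum c_\lambda<\infty$. By Lemmas \ref{L4} and \ref{cubic}, the difference $\rho=\psi-\psi^\ell$ satisfies, on $[0,t]\times S^1$,
\[
\|\rho\|_{L^\infty L^2}+t^{-1/8}\|\rho\|_{L^4_{t,x}}\lesssim\ep+t^{1/2}.
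\]
Replacing $\psi$ by $\psi^\ell$ in the time integral of (\ref{theta}) therefore costs
\[
C\iint(|\rho|+|\rho|^3)\,dx\,dt\lesssim\ep t^{3/4}+t^{3/2}.
\]

Next, the coefficients of $S$ in our frame are bounded in $H^1$. By (\ref{ut}) they satisfy
\[
\pa_tS=\pa_xO(|\psi|)+O(|\psi|+|\psi|^2+\|A\|_\infty).
\]
By Lemma \ref{cubic} this gives $\|S(t)-S(0)\|_{H^{-1}}\lesssim t^{3/4}$. Interpolating, we get $\|S(t)-S_*\|_2\lesssim\ep+t^{3/8}$, where $S_*(x)$ is the value of $S$ at $u^*(x)$.

Let $\varphi(t)=\int_0^t\theta$. On the second block we may drop the phase factor $\exp(-i\int_0^t\theta^2)=1+O(t)$ from $\psi^\ell$. The three blocks of $\psi^\ell$ then become $1$, $Y/\sqrt2$ and $Y'/\sqrt2$, where
\[
Y=\sum_\lambda c_\lambda e^{i\lambda x-i\lambda^2t-2i\lambda\varphi}(1,i),\qquad
Y'=\sum_\lambda c_\lambda e^{i\lambda x-i\lambda^2t}(1,i).
\]
Let $\Sigma(t)$ be the integral over $S^1$ of $S_*$ evaluated on this vector. We have shown that
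\begin{equation}\label{ode}
\theta(t)=\tanh2\ep+\int_0^t\Sigma(t')\,dt'+O(\ep t^{3/4}+t^{11/8}).
\end{equation}

To estimate $\Sigma$, first replace $S_*$ by the value $S_\circ$ of $S$ at $(x,0,0)$. At that point $dL_\omega L_\omega^{-1}=i\,d\omega\,j$. Differentiating (\ref{omega}) once and twice gives
\[
\omega_x=1+Y_1-Y_1',\qquad H=-2i\big(\omega_x\bar Y_2-\bar Y_2'\big).
\]
Hence
\[
S_\circ=\frac1\pi\Re\,2i\big(|\omega_x|^2\bar Y_2-\bar\omega_x\bar Y_2'\big).
\]
All the $\lambda$ are positive, and none is the sum of two others or twice another. So the only monomial with nonzero mean is $(Y_1-Y_1')\bar Y_2$, and
\[
\int_{S^1}S_\circ\,dx=4\sum_\lambda c_\lambda^2(1-\cos2\lambda\varphi)\gtrsim\kappa^2|\varphi|^{1/10}.
\]
For the last inequality, valid for small $\varphi\ne0$, keep one term with $\frac12\le2\lambda|\varphi|\le2$.

Both $S_*$ and $S_\circ$ vanish when $Y=Y'$, because $\omega=\zeta$ on the affine subspace $a=b$. So $S_*-S_\circ$ is a sum of monomials of degree at most three, each containing a component of $Y-Y'$ or of its conjugate. Their coefficients are $O(\kappa)$ in $H^1$.

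Expand these monomials in Fourier modes. The mode $\lambda$ of $Y-Y'$ has size $O(c_\lambda\min(1,\lambda|\varphi|))$. By lacunarity there are two possibilities. Either its frequency is cancelled exactly by that of another factor, or the total frequency of the factors has modulus at least $\lambda/2$. In the second case the relevant Fourier mode of the coefficient is $O(1/\lambda)$. Therefore
\[
\Big|\int_{S^1}(S_*-S_\circ)\,dx\Big|\lesssim\kappa\sum_\lambda c_\lambda^2\min(1,\lambda|\varphi|)+|\varphi|\lesssim\kappa^3|\varphi|^{1/10}+|\varphi| .
\]
Now fix $\kappa$ small. As $|\varphi|\lesssim t$, we obtain $\Sigma\ge c|\varphi|^{1/10}$ for small $t$. So (\ref{ode}) gives, for small $\ep$ and on an interval independent of $\ep$,
\[
\theta(t)\ge\ep+c\int_0^t|\varphi|^{1/10}dt'-Ct^{11/8}.
\]

Suppose that $t$ is the first time at which $\theta(t)=t^{5/4}$. Then $t>0$, and $\varphi(t')\ge\frac49t'^{\,9/4}$ for $t'\le t$. It follows that
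\[
t^{5/4}\ge c't^{49/40}-Ct^{11/8}.
\]
Since $49/40<5/4<11/8$, this is impossible for $t\le t_0$, where $t_0>0$ is independent of $\ep$. This proves Theorem \ref{main3}. \qed

\begin{thebibliography}{NSVZ}

\bibitem[BW]{BW} P. Baird, J. C. Wood, Hermitian structures and harmonic morphisms in higher dimensional Euclidean spaces, Internat. J. Math. 6 (1995).

\bibitem[BS]{BS} J. L. Bona, R. Smith, The initial-value problem for the Korteweg--de Vries equation, Philos. Trans. Roy. Soc. London A 278 (1975).

\bibitem[Bo]{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993).

\bibitem[Br]{Br} A. Bressan, Hyperbolic systems of conservation laws, Oxford University Press, 2000.

\bibitem[BGT]{BGT} N. Burq, P. G\'erard, N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, Amer. J. Math. 126 (2004).

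\bibitem[Ca]{Ca} T. Cazenave, Semilinear Schr\"odinger equations, Courant Lecture Notes 10, 2003.

\bibitem[CSU]{CSU} N.-H. Chang, J. Shatah, K. Uhlenbeck, Schr\"odinger maps, Comm. Pure Appl. Math. 53 (2000).

\bibitem[Ch]{Ch} H. Chihara, Schr\"odinger flow into almost Hermitian manifolds, Bull. Lond. Math. Soc. 45 (2013); arXiv:0807.3395.

\bibitem[CK]{CK} M. Christ, A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).

\bibitem[D]{D} W.-Y. Ding, On the Schr\"odinger flows, Proc. ICM Beijing 2002; arXiv:math/0304263.

\bibitem[DW1]{DW1} W.-Y. Ding, Y.-D. Wang, Schr\"odinger flow of maps into symplectic manifolds, Sci. China A 41 (1998).

\bibitem[DW2]{DW2} W.-Y. Ding, Y.-D. Wang, Local Schr\"odinger flow into K\"ahler manifolds, Sci. China A 44 (2001).

\bibitem[DL]{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989).

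\bibitem[G]{G} A. Gr\"unrock, On the Cauchy- and periodic boundary value problem for a certain class of derivative nonlinear Schr\"odinger equations, preprint, 2000.

\bibitem[HITW]{HITW} J. K. Hunter, M. Ifrim, D. Tataru, T. K. Wong, Long time solutions for a Burgers--Hilbert equation via a modified energy method, Proc. Amer. Math. Soc. 143 (2015).

\bibitem[IKT]{IKT} A. D. Ionescu, C. E. Kenig, D. Tataru, Global well-posedness of the KP-I initial-value problem in the energy space, Invent. Math. 173 (2008).

\bibitem[JS]{JS} R. L. Jerrard, D. Smets, On Schr\"odinger maps from $T^1$ to $S^2$, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012); arXiv:1105.2736.

\bibitem[Ko]{Ko} N. Koiso, The vortex filament equation and a semilinear Schr\"odinger equation in a Hermitian symmetric space, Osaka J. Math. 34 (1997).

\bibitem[M]{M} H. McGahagan, An approximation scheme for Schr\"odinger maps, Comm. Partial Differential Equations 32 (2007).

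\bibitem[NSVZ]{NSVZ} A. Nahmod, J. Shatah, L. Vega, C. Zeng, Schr\"odinger maps and their associated frame systems, Int. Math. Res. Not. (2007); arXiv:math/0612481.

\bibitem[OT]{OT} T. Ozawa, Y. Tsutsumi, Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations, Differential Integral Equations 11 (1998).

\bibitem[RRS]{RRS} I. Rodnianski, Y. A. Rubinstein, G. Staffilani, On the global well-posedness of the one-dimensional Schr\"odinger map flow, Anal. PDE 2 (2009), 187--209; arXiv:0811.0848.

\bibitem[Sh]{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, Comm. Pure Appl. Math. 38 (1985).

\bibitem[SSB]{SSB} P.-L. Sulem, C. Sulem, C. Bardos, On the continuous limit for a system of classical spins, Comm. Math. Phys. 107 (1986).

\bibitem[Ta]{Ta} T. Tao, Global regularity of wave maps I, Int. Math. Res. Not. (2001).

\bibitem[TU]{TU} C.-L. Terng, K. Uhlenbeck, Schr\"odinger flows on Grassmannians, AMS/IP Stud. Adv. Math. 36 (2006).

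\bibitem[TZ]{TZ} L. Tu, Y. Zhou, Low-regularity Schr\"odinger map flow on high-dimensional periodic domains, arXiv:2606.12926.

\bibitem[WZ]{WZ} S. Wang, Y. Zhou, Periodic Schr\"odinger map flow on K\"ahler manifolds, arXiv:2302.09969.

\bibitem[Z]{Z} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, Studia Math. 50 (1974).

\end{thebibliography}

\end{document}
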